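\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{{\cal E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\sect}[1]{\par\vspace{0.5cm}{\bf #1}}

\begin{document}
\title{Aldous' Spectral Gap Property for the Finite Special Linear Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} A weighted graph on $n$ vertices defines a random walk on $SL(n,q)$ by elementary row operations. We show that, for $n$ large in terms of $q$ and for all weights, this walk has exactly the same spectral gap as the motion of one column. This is the linear analogue of Aldous' conjecture on the interchange process. We also find the order of the gap for every graph, and its asymptotics for the complete graph.

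\vskip0.5cm

\sect{1 Introduction.}
Let $G=SL(n,q)$, $n\geq 2$, act on $V=\F_q^n$, and let $e_{ij}(a)\in G$ be the elementary matrix which adds $ax_j$ to the coordinate $x_i$. Fix weights $w_{ij}=w_{ji}\geq 0$ whose support is a connected graph on $[n]=\{1,\ldots,n\}$. The {\it row operation walk} is the Markov chain on $G$ in which, at rate $w_{ij}$, a uniformly random multiple of row $j$ is added to row $i$. Denote by $\gamma$ its spectral gap. A single column of the matrix is itself a Markov chain on $V\setminus\{0\}$, with a gap $\gamma_1\geq\gamma$. We ask whether
\begin{equation}\label{aldous}
\gamma=\gamma_1 .
\end{equation}

If rows are transposed instead of added, the group becomes $S_n$ and (\ref{aldous}) becomes Aldous' conjecture, proved for all weights by Caputo, Liggett and Richthammer \cite{CLR}. Their theorem raised the problem of finding the same phenomenon in other families of groups. Cesi \cite{Cesi} found it for signed permutations, and Alon and Puder \cite{AP} studied a conjectural version for the compact unitary groups. Over finite fields the closest result concerns unitriangular matrices and the oriented path. There Ganguly and Martinelli \cite{GM}, building on Peres and Sly \cite{PS}, identified the gap with that of one column.

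The walk on $G$ goes back to Diaconis and Saloff-Coste \cite{DS}. For $q=2$ it is a random circuit of CNOT gates on the given graph. As far as we know, (\ref{aldous}) was open even for the complete graph. In that case the column chain was studied in \cite{CG,BP}, and Kassabov \cite{Kas} found the order of $\gamma$ by estimating Kazhdan constants. His lower bound for these constants was improved by Kaluba, Kielak and Nowak \cite{KKN} to one half of the known upper bound, asymptotically.

We prove that (\ref{aldous}) {\it holds for all weights as soon as $n\geq\exp(Cq^4\log q)$}, with $C$ an absolute constant. Moreover, $\gamma/\gamma_1\to1$ as $n\to\infty$, uniformly in the weights and in $q$. We do not prove (\ref{aldous}) for small $n$.

In Sections 2--4 we show that $\gamma$ is comparable with the minimum cut of the graph, for all $n$ and $q$. In Section 5 we replace a vector of low energy by one which is fixed by the subgroup $SL(K)$ of some set $K$ of vertices. Section 6 attaches to such a vector a random pair of subspaces, one of vectors and one of covectors. The main theorem is deduced from this in Section 7. In Section 8 we compute the gap of the complete graph asymptotically and remove the factor 2 in the Kazhdan constant of $SL(n,p)$.

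\sect{2 The energy and the level.}
It costs nothing to allow nonuniform multiples. For $i\neq j$ let $\mu_{ij}$ be a probability measure on $\F_q$ with $\mu_{ij}(a)=\mu_{ij}(-a)$. Suppose that, for some $0<\beta\leq1$, all nontrivial Fourier coefficients of all $\mu_{ij}$ are at most $1-\beta$. The walk multiplies by $e_{ij}(a)$ at rate $w_{ij}\mu_{ij}(a)$. For uniform measures $\beta=1$.

All representations are unitary and finite dimensional. For a vector $f$ put
$$D_g(f)=\tfrac12\|gf-f\|^2,\qquad D_{ij}(f)=\sum_a\mu_{ij}(a)D_{e_{ij}(a)}(f),\qquad \E(f)=\sum_{i\neq j}w_{ij}D_{ij}(f).$$
We call $\E(f)$ the {\it energy}. Let $\gamma(\pi)$ be the least energy of a unit vector in the representation $\pi$. Then $\gamma$ is the minimum of $\gamma(\pi)$ over the nontrivial irreducible $\pi$, and $\gamma_1$ is the minimum over those which occur in $\ell^2(V)$.

Let $X_{ij}=\{e_{ij}(a):a\in\F_q\}$, and let $P_{ij}$ be the projection on the $X_{ij}$-fixed vectors. Diagonalizing $X_{ij}$ gives
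\begin{equation}\label{compare}
\beta\|(1-P_{ij})f\|^2\leq D_{ij}(f)\leq 2\|(1-P_{ij})f\|^2 .
\end{equation}
For $C\subset[n]$ let $SL(C)$ be generated by the $X_{ij}$ with $i,j\in C$, and let $P_C$ be the projection on its fixed vectors. We write $V_C$ and $V_C^*$ for the vectors and covectors whose coordinates vanish outside $C$. On covectors, $e_{ij}(a)$ acts by subtracting $a\xi_i$ from $\xi_j$. We fix a nontrivial additive character $\chi$ of $\F_q$.

\begin{lemma}\label{amp}
Suppose that a representation is an orthogonal sum of subspaces ${\cal H}_\alpha$, and that $g$ permutes the indices so that $g{\cal H}_\alpha={\cal H}_{g\alpha}$. For $f=\sum f_\alpha$ put $F(\alpha)=\|f_\alpha\|$. Then
$$D_g(F)\leq\tfrac12\sum_{\alpha:\,g\alpha\neq\alpha}\|gf_\alpha-f_{g\alpha}\|^2\leq D_g(f).$$
\end{lemma}
{\it Proof.} Fixed indices contribute nothing to $D_g(F)$. For the others use $|F(\alpha)-F(g\alpha)|\leq\|gf_\alpha-f_{g\alpha}\|$. $\Box$

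\vspace{0.3cm}
Regard $V^k$ as the set of $n$ by $k$ matrices. The character of $\ell^2(V^k)$ is $q^{k\dim\ker(g-1)}$, and the orbit of a matrix of rank $j$ is isomorphic to an orbit in $V^j$ (see Gnedin and Kerov \cite{GK}, Propositions 1 and 5). The representation on $k$-tuples of covectors has the same character. The {\it level} of an irreducible $\pi$ is the least $k$ such that $\pi$ occurs in $\ell^2(V^k)$; compare \cite{GLT,GH}. Thus $\gamma_1$ is the minimum of $\gamma(\pi)$ over level one.

A transvection is a matrix $1+v\otimes\xi$ with $v\neq0$, $\xi\neq0$ and $\xi(v)=0$. The average of all transvections acts in an irreducible $\pi$ as a real scalar $\omega(\pi)$. Sharper estimates of this scalar are known \cite{GH}, but the following are enough for us.

\begin{lemma}\label{omega}
Let $\pi$ be irreducible of level $k\geq1$. Then $\omega(\pi)\leq1/2$. If $k<n$, then also $|\omega(\pi)|\leq q^{-k}+3q^{k-n}$.
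\end{lemma}
{\it Proof.} The groups $\prod_jX_{1j}$ and $\prod_jX_{j1}$ generate $G$. Hence for one of them, say $U$, the fixed space has dimension at most $\frac12\dim\pi$. The conjugates of $U\setminus\{1\}$ partition the set of transvections. Therefore $(1+(|U|-1)\omega)/|U|\leq1/2$, which gives the first claim.

Take $h\neq0$ in a copy of $\pi$ in $\ell^2(V^k)$. Since $\pi$ does not occur in $\ell^2(V^{k-1})$, the function $h$ vanishes on matrices of rank less than $k$. For the same reason
\begin{equation}\label{harm}
\sum_{v\in V}h(X+v\otimes c)=0
\end{equation}
for every nonzero row $c$ of length $k$, because this sum is a function of the restriction of $X$ to $\ker c$ which depends equivariantly on $h$.

Let $X$ maximize $|h|$. Then $\omega h(X)$ is the mean of $h(X+v\otimes\xi X)$ over the pairs $(v,\xi)$ which define transvections. The pairs with $v$ in the column space of $X$ have proportion at most $q^{k-n}$. For the other pairs, $c=\xi X$ is independent of $v$ and vanishes with probability at most $q^{-k}$. By (\ref{harm}), those with $c\neq0$ contribute at most $q^k|h(X)|/(q^n-1)$ in absolute value. The three bounds add up to the second claim. $\Box$

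\sect{3 Two kinds of particles on a tree.}
We view a pair $z=(x,\xi)\in V_C\times V_C^*$ as a configuration on $C$, in which $i$ is {\it occupied} if $(x_i,\xi_i)\neq(0,0)$. Let $Z_{ij}$ be the set of configurations with $x_j\xi_i=0$. It is $X_{ij}$-invariant, and on it $X_{ij}$ moves at most one of $x$ and $\xi$. The next lemma shows that such moves already carry the particles quickly to a given vertex. For one kind of particle on a path, this is close to the positivity of the gap of the East model \cite{AD}.

\begin{lemma}\label{hardy}
Let $T$ be a tree on $C$ with root $o$. Let $F$ be a function on configurations which vanishes at $(0,0)$ and whenever $o$ is occupied. Then
$$\|F\|^2\leq420\,S,\qquad S=\sum_{(i,j)}\|1_{Z_{ij}}(1-P_{ij})F\|^2,$$
where $(i,j)$ runs over the edges of $T$ with both orientations.
\end{lemma}
{\it Proof.} Let $\Omega$ be the set of nonzero configurations with $o$ empty. For $z\in\Omega$ choose an occupied vertex $v$ nearest to $o$, and a kind ($x$ or $\xi$) whose coordinate at $v$ is nonzero. We change only coordinates of that kind. Let $z^1$ be obtained from $z^0=z$ by putting 1 at the parent $p$ of $v$. If $p=o$, set $z^2=z^3=z^1$. Otherwise obtain $z^2$ from $z^1$ by putting 1 at the parent $p'$ of $p$, and obtain $z^3$ from $z^2$ by restoring 0 at $p$.

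The vertices $p,p'$ are empty in $z$. Hence each change is made within one orbit of some $X_{ij}$ in $Z_{ij}$. The groups are $X_{pv},X_{p'p},X_{pv}$ for the kind $x$, and their transposes for the kind $\xi$. For $y,y'$ in one $X_{ij}$-orbit and $R=(1-P_{ij})F$ we have
$$|F(y)-F(y')|^2\leq2|R(y)|^2+2|R(y')|^2.$$

The map $z\mapsto z^1$ is injective. So are $z\mapsto z^2$ and $z\mapsto z^3$ on the configurations with $p\neq o$. Indeed, $z$ is recovered by erasing, once or twice, the unique occupied vertex nearest to $o$. It follows that
\begin{equation}\label{steps}
\sum_{z\in\Omega}|F(z^{m-1})-F(z^m)|^2\leq4S,\qquad m=1,2,3.
\end{equation}
For $p\neq o$ the two smallest depths of occupied vertices differ by 1 in $z^2$ and by 2 in $z^3$. So the last two maps have disjoint images. For $p=o$ we have $F(z^2)=F(z^3)=0$. Therefore $\sum_z|F(z^m)|^2\leq\frac12\|F\|^2$ for $m=2$ or for $m=3$. Now (\ref{steps}) and the triangle inequality give $(1-2^{-1/2})\|F\|\leq6\sqrt S$. $\Box$

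\sect{4 The gap and the minimum cut.}
For $K\subset[n]$ let $\partial K=\sum_{i\in K,\,j\notin K}w_{ij}$. Let $\lambda>0$ be the minimum of $\partial K$ over the proper nonempty subsets. Call $C\subset[n]$ {\it $s$-connected} if, for every partition of $C$ into two nonempty parts, the pairs joining the parts have total weight at least $s$. Thus $[n]$ is $\lambda$-connected, and a singleton is $s$-connected for all $s$.

Suppose that each unordered pair $e$ also has a length $\ell_e\geq0$. We write $\ell(T)$ for the total length of a tree $T$. Trees may use pairs of weight zero. The next fact is standard.

\begin{lemma}\label{mst}
An $s$-connected set $C$ has a spanning tree with $\ell(T)\leq\frac2s\sum_{e\subset C}w_e\ell_e$.
\end{lemma}
{\it Proof.} Let $N(t)$ be the number of components of the graph on $C$ formed by the pairs of length at most $t$. The greedy spanning tree has length $\int_0^\infty(N(t)-1)\,dt$. If $N(t)\geq2$, the pairs in $C$ of length greater than $t$ have weight at least $sN(t)/2$. Integrate over $t$. $\Box$

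\vspace{0.3cm}
A vector $f$ defines the lengths
\begin{equation}\label{length}
\ell_{\{i,j\}}=\|(1-P_{ij})f\|^2+\|(1-P_{ji})f\|^2,\qquad\mbox{with}\quad\sum_ew_e\ell_e\leq\E(f)/\beta .
\end{equation}
The next proof follows the scheme of Burger and Shalom \cite{Bur,Sha}, also used in \cite{Kas}. One decomposes under an abelian subgroup and then applies bounded generation.

\begin{proposition}\label{tree}
For every tree $T$ on $C\subset[n]$ and every $f$, the lengths {\rm(\ref{length})} satisfy $\|f-P_Cf\|^2\leq c_1\ell(T)$, where $c_1=42000$.
\end{proposition}
{\it Proof.} Assume $|C|\geq2$ and fix $o\in C$. Let $U^+=\prod X_{oj}$ and $U^-=\prod X_{jo}$, with $j\in C\setminus\{o\}$. Write $f=\sum f_x$ over $x\in V_{C\setminus\{o\}}$, where $e_{oj}(a)f_x=\chi(ax_j)f_x$. The group $SL(C\setminus\{o\})$ permutes these eigenspaces by its action on the vectors $x$. Put $F(x,0)=\|f_x\|$ for $x\neq0$, and let $F$ vanish on all other configurations.

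We claim that $\|(1-P_{ij})F\|\leq\|(1-P_{ij})f\|$ for $i,j\in C$. For $i,j\neq o$ this is Lemma \ref{amp}, averaged over $X_{ij}$. For $j=o$ the left side is zero. For $i=o$ its square is $(1-1/q)\sum_{x_j\neq0}\|f_x\|^2$, and the last sum equals $\|(1-P_{oj})f\|^2$.

By Lemma \ref{hardy}, $f$ is within distance $\rho=\sqrt{420\,\ell(T)}$ of the $U^+$-fixed vector $f_0$. So each element of $U^+$ moves $f$ by at most $2\rho$. The same holds for $U^-$ by symmetry.

Let $t=1+v\otimes\xi$ be a transvection in $SL(C)$. An element of $U^+$ makes $v_o$ nonzero, and then an element of $U^-$ clears the other coordinates of $v$. These two conjugations bring $t$ into $U^+$. Hence $t$ is a product of five elements of $U^+\cup U^-$, and $\|tf-f\|\leq10\rho$. By the first claim of Lemma \ref{omega} for $SL(C)$, the mean of $\|tf-f\|^2$ over all $t$ is at least $\|f-P_Cf\|^2$. $\Box$

\begin{theorem}\label{cut}
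For all $n$, $q$ and all weights, $\ \beta\lambda/(2c_1)\leq\gamma\leq\gamma_1\leq2\lambda$.
\end{theorem}
{\it Proof.} The lower bound follows from (\ref{length}), Lemma \ref{mst} and Proposition \ref{tree} with $C=[n]$. For the upper bound let $\partial S=\lambda$. On $V\setminus\{0\}$ take the indicator of $V_S$ minus its mean. This function is fixed by $X_{ij}$ unless $j\in S$ and $i\notin S$. Apply (\ref{compare}). $\Box$

\vspace{0.3cm}
{\large Example.} The same estimate applies to the point $V_S$ of the Grassmannian, and gives $\gamma(\pi)\leq2\lambda$ for every constituent of the representation on $|S|$-dimensional subspaces. For a path with equal weights these have all levels up to $n/2$. So $\gamma(\pi)$ need not grow with the level, and estimates which lose a constant factor cannot prove (\ref{aldous}) even for high levels.

\sect{5 A quiet set of vertices.}
We look for a set $K$ such that averaging over $SL(K)$ hardly changes a given vector or its energy. The weights may have very different sizes, so the boundary of $K$ has to be controlled as well. The reweighting in the next proof is that of Bencz\'ur and Karger \cite{BK}.

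\begin{lemma}\label{quiet}
Let $R\geq2$ be an integer and $0<\delta<1$. Put $M=\lceil140R^2/\delta\rceil$ and $L=\lceil8M/\delta\rceil$, and suppose $n\geq RM^L$. For any lengths there are a set $K$ with $|K|\geq R$ and a tree $T$ whose vertex set contains $K$ such that
$$(\partial K+\lambda)\,\ell(T)\leq\delta W,\qquad W=\sum_ew_e\ell_e .$$
\end{lemma}
{\it Proof.} Scale the weights so that $\lambda=1$, and put $C_0=[n]$. Given a $2^t$-connected set $C_t$, split it repeatedly along cuts of weight less than $2^{t+1}$. We end with $m_t\geq1$ parts, all $2^{t+1}$-connected. The total weight between the parts is at most $2^{t+1}(m_t-1)$. Let $C_{t+1}$ be a largest part. If $m_u\leq M$ for all $u<t$, then
\begin{equation}\label{bd}
|C_t|\geq n/M^t,\qquad\partial C_t+1\leq2^{t+1}M .
\end{equation}

Suppose first that $m_t\leq M$ for all $t<L$. For a pair $e$ let $t(e)$ be the largest $t<L$ with $e\subset C_t$, and put $w'_e=2^{-t(e)}w_e$. Each $C_t$, $t<L$, is 1-connected for $w'$. Indeed, given a partition of $C_t$ in two, take the largest $u<L$ such that $C_u$ meets both sides. The crossing pairs inside $C_u$ have $t(e)=u$ and total $w$-weight at least $2^u$. Lemma \ref{mst} now gives spanning trees $T_t$ of $C_t$ with
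$$\sum_{t<L}2^t\ell(T_t)\leq2\sum_ew_e\ell_e\sum_{t\leq t(e)}2^{t-t(e)}\leq4W .$$
For some $t$ we have $2^t\ell(T_t)\leq4W/L$. By (\ref{bd}) we may take $K=C_t$.

Otherwise let $t$ be the first index with $m=m_t>M$. By (\ref{bd}), the boundaries of the $m$ parts of $C_t$ add up to at most $6\cdot2^tm$. By Lemma \ref{mst}, the set $C_t$ has a spanning tree of length at most $2^{1-t}W$, and the parts have spanning trees of total length at most $2^{-t}W$.

Walk around the first tree, using each edge twice, and list the parts in the order of their first visits. Form $N=\lfloor m/R\rfloor\geq m/(2R)$ disjoint groups of $R$ consecutive parts, with unions $K_1,\ldots,K_N$. For each group take the trees of its parts, together with the stretch of the walk spanned by their first visits. This graph is connected, so it contains a tree $T_a$ covering $K_a$. The stretches do not overlap in time. Hence
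$$\sum_a\ell(T_a)\leq5\cdot2^{-t}W,\qquad\sum_a(\partial K_a+1)\leq7\cdot2^tm .$$
By the Cauchy--Schwarz inequality, some $a$ satisfies
$$(\partial K_a+1)\,\ell(T_a)\leq35mW/N^2\leq140R^2W/m\leq\delta W.\qquad\Box$$

\begin{proposition}\label{inv}
Let $r\geq1$ and $0<\varepsilon<1$, and let $n$ be large in terms of $r,\varepsilon,\beta$. If $\gamma(\pi)\leq4\lambda$, then there are a set $K$ of $2r$ vertices and an $SL(K)$-fixed unit vector in $\pi$ of energy at most $\gamma(\pi)+\varepsilon\lambda$.
\end{proposition}
{\it Proof.} Let $f$ be a unit vector of energy $\gamma(\pi)$. Put $\tau=\varepsilon/20$. Apply Lemma \ref{quiet} to the lengths (\ref{length}), with $R=2r$ and $\delta=\beta\tau^2/(4c_1)$. By Proposition \ref{tree}, the vector $h=P_Kf$ satisfies
$$(\partial K+\lambda)\|f-h\|^2\leq\tau^2\lambda .$$
In particular $\|h\|^2\geq1-\tau^2$.

For $i,j\in K$ we have $D_{ij}(h)=0$. For $i,j\notin K$ we have $D_{ij}(h)\leq D_{ij}(f)$, since $X_{ij}$ commutes with $P_K$. The remaining terms of $\E$ make up a nonnegative quadratic form $\E_\partial$, and
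$$\E_\partial(f)\leq4\lambda,\qquad\E_\partial(f-h)\leq4\,\partial K\,\|f-h\|^2\leq4\tau^2\lambda .$$
The triangle inequality for $\sqrt{\E_\partial}$ gives $\E(h)\leq\E(f)+10\tau\lambda$. Hence $\E(h)/\|h\|^2\leq\E(f)+20\tau\lambda$. Finally, replace $K$ by any subset of size $2r$. $\Box$

\sect{6 The amplitude $F(A,B)$.}
In this section $r\geq4$ and $n\geq4r$. We fix a set $K$ of $2r$ vertices, with complement $J$, and a unit vector $f$ fixed by $SL(K)$. Split $K$ into halves $K_1,K_2$ and consider the abelian groups
$$U_1=\prod_{i\in K_1,\,j\in J}X_{ij},\qquad U_2=\prod_{i\in K_2,\,j\in J}X_{ji}.$$
They generate a Heisenberg group. Its commutator subgroup $\prod_{i\in K_1,\,i'\in K_2}X_{ii'}$ is central and lies in $SL(K)$. The space fixed by this subgroup contains $f$ and is invariant under $U_1$, $U_2$ and $SL(J)$. On this space $U_1$ and $U_2$ commute.

Their joint eigenspaces are labelled by vectors $x^{(i)}\in V_J$, $i\in K_1$, and covectors $\xi^{(i)}\in V_J^*$, $i\in K_2$. Here $e_{ij}(a)\in U_1$ acts by $\chi(ax_j^{(i)})$, and $e_{ji}(a)\in U_2$ acts by $\chi(a\xi_j^{(i)})$. The group $SL(J)$ permutes the eigenspaces by its natural action on the labels.

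For subspaces $A\subset V$ and $B\subset V^*$, let $F(A,B)$ be the norm of the component of $f$ on which the $x^{(i)}$ span $A$ and the $\xi^{(i)}$ span $B$. We call $F$ the {\it amplitude} of $f$. It is a unit vector in the permutation representation of the whole group $G$ on pairs $(A,B)$. It vanishes unless $A\subset V_J$ and $B\subset V_J^*$.

\begin{proposition}\label{dom}
We have $\E(F)\leq\E(f)$.
\end{proposition}
{\it Proof.} We check that $D_g(F)\leq D_g(f)$ for each $g=e_{ij}(a)$, $a\neq0$. For $i,j\in J$ this is Lemma \ref{amp}. For $i,j\in K$ the support of $F$ is fixed pointwise.

Let $i\in K$ and $j\in J$. A pair in the support is fixed by $g$ if the coordinate $x_j$ vanishes on $A$. Otherwise it is moved out of the support. So $D_g(F)$ is the sum of $F^2$ over the pairs of the second kind. This is the squared distance from $f$ to the vectors fixed by $H=\prod_{i'\in K_1}X_{i'j}$, which equals the mean of $D_u(f)$ over $u\in H$. Every $u\neq1$ in $H$ is conjugate to $g$ under $SL(K)$, and so $D_u(f)=D_g(f)$. Thus $D_g(F)=(1-q^{-r})D_g(f)$.

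The case $i\in J$, $j\in K$ is the same, with $B$ in place of $A$. $\Box$

\vspace{0.3cm}
The dimensions of $A$ and $B$ are ranks in the sense of Howe (see \cite{GH}). We need to know that they cannot both be small.

\begin{proposition}\label{unc}
Suppose that $f$ lies in an irreducible $\pi$ of level $k$, and let $d\in\{0,1\}$ be less than $k$. Then
$$\sum_{\dim A+\dim B\leq d}F(A,B)^2\leq3600\,q^{2-r}.$$
\end{proposition}
{\it Proof.} The inverse transpose automorphism preserves the level and exchanges the roles of $A$ and $B$. So it suffices to bound the sum over $A=0$, $\dim B\leq d$ by $1800\,q^{2-r}$.

Define $U^+\supset U_1$ and $U^-\supset U_2$ by letting $i$ run over all of $K$. Characters of either group are labelled by $K\times J$ matrices. Let $P$ and $P_1$ project on the vectors fixed by $U^+$ and by $U_1$. Let $Q$ and $Q_2$ project on the sums of the eigenspaces of $U^-$ and of $U_2$ with labels of rank at most $d$. The sum in question is $\|v\|^2$, where
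$$v=P_1Q_2f=Q_2P_1f .$$

The projections $P$ and $Q$ commute with $SL(K)$. If $h$ is fixed by $SL(K)$, the norms of its components are constant on the $SL(K)$-orbits of labels. Take a label of rank greater than $d$, and choose $d+1$ independent columns in it. A random element of $SL(K)$ turns them into a uniform independent tuple in $\F_q^K$. The restrictions of these columns to a given half of $K$ are dependent with probability at most $(1+q)q^{-r}$. Therefore
$$\|(P_1-P)h\|\leq\eta\|h\|,\qquad\|(Q_2-Q)h\|\leq\eta\|h\|,\qquad\mbox{where }\eta^2=2q^{1-r}.$$
It follows that both $a=PQf$ and $b=QPf$ are within $2\eta$ of $v$.

Let $\Gamma$ be the average of the elements $1+y\otimes\zeta\in U^-$ over all $y\in V_J$ and $\zeta\in V_K^*$. It acts as $q^{-m}$ on an eigenspace whose label has rank $m$. Hence $0\leq\Gamma\leq1$ and
\begin{equation}\label{low}
\langle\Gamma b,b\rangle\geq q^{-d}\|b\|^2 .
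\end{equation}

Since $a$ is fixed by $U^+$, we may compute $\langle\Gamma a,a\rangle$ after conjugating by a random $1+Y\in U^+$, where $Y:V_J\to V_K$. This replaces $1+y\otimes\zeta$ by $1+(y+Yy)\otimes(\zeta-\zeta Y)$. Given that $y,\zeta\neq0$, the result is uniform among the transvections whose vector has nonzero $J$-part and whose covector has nonzero $K$-part. This condition on a transvection, and the condition $y,\zeta\neq0$, each fail with probability at most $2q^{-2r}$. Thus
$$\langle\Gamma a,a\rangle\leq(\omega(\pi)+4q^{-2r})\|a\|^2 .$$
The vector $a$ is fixed by $SL(K)U^+$, which is the stabilizer of the coordinate covectors indexed by $J$. So either $a=0$ or $k\leq n-2r$. In both cases Lemma \ref{omega} and $r\geq4$ give
\begin{equation}\label{up}
\langle\Gamma a,a\rangle\leq(q^{-d-1}+7q^{-2r})\|a\|^2\leq\tfrac9{16}\,q^{-d}\|a\|^2 .
\end{equation}
Since $\|\Gamma^{1/2}(a-b)\|\leq4\eta$, we get from (\ref{low}) and (\ref{up})
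$$\|v\|-2\eta\leq\tfrac34(\|v\|+2\eta)+4\sqrt q\,\eta .$$
Hence $\|v\|\leq30\sqrt q\,\eta$, as required. $\Box$

\sect{7 The spectral gap.}
Keep $K$ and $J$ as above. Let $\gamma_*$ be the least energy of a unit function which is supported on $V_J\setminus\{0\}$ or on $V_J^*\setminus\{0\}$. Each of these sets has density at most $q^{-2r}$ in its $G$-orbit, so the projection of such a function on the constants has squared norm at most $q^{-2r}$. Hence
\begin{equation}\label{star}
\gamma_*\geq(1-q^{-2r})\gamma_1 .
\end{equation}

\begin{lemma}\label{sector}
Let $F$ be a unit function supported on the pairs $A\subset V_J$, $B\subset V_J^*$ of fixed dimensions $a,b$.
\begin{itemize}
\item[{\rm(i)}] If $a+b\geq1$, then $\E(F)\geq\gamma_*$.
\item[{\rm(ii)}] If $a\geq2$ or $b\geq2$, then $\E(F)\geq(1+1/q)\gamma_*$.
\item[{\rm(iii)}] If $a=b=1$, then $\E(F)\geq\gamma_*+\beta\lambda/1680$.
\end{itemize}
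\end{lemma}
{\it Proof.} Let $a\geq1$; the case $b\geq1$ is symmetric. Define a nonnegative unit function on nonzero vectors by
$$\phi(x)^2=\frac1{q^a-1}\sum_{A\ni x}\sum_B|F(A,B)|^2 .$$
It is supported on $V_J$, so $\E(\phi)\geq\gamma_*$. Lift $F/\sqrt{q^a-1}$ to the triples $(x,A,B)$ with $0\neq x\in A$, and apply Lemma \ref{amp} with index $x$. An element $g\in X_{ij}$ fixes all $x$ with $x_j=0$. Therefore
\begin{equation}\label{fraction}
D_g(\phi)\leq\frac12\sum_{A,B}\frac{|\{x\in A:x_j\neq0\}|}{q^a-1}\,|F(gA,gB)-F(A,B)|^2 .
\end{equation}
The fraction is at most $(q^a-q^{a-1})/(q^a-1)$. This equals 1 for $a=1$ and is at most $q/(q+1)$ for $a\geq2$, which proves (i) and (ii).

For (iii), identify $F$ with the unit function $F(\F_qx,\F_q\xi)/(q-1)$ of a nonzero vector and a nonzero covector. Let $\phi^*$ be the analogue of $\phi$ on covectors. By (\ref{fraction}),
$$D_{ij}(\phi)\leq D_{ij}(1_{x_j\neq0}F),\qquad D_{ij}(\phi^*)\leq D_{ij}(1_{\xi_i\neq0}F).$$
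The sets $\{x_j\neq0\}$, $\{\xi_i\neq0\}$ and $Z_{ij}$ are $X_{ij}$-invariant, and no configuration lies in all three. Using (\ref{compare}), we obtain
$$2\E(F)\geq\E(\phi)+\E(\phi^*)+\beta\sum_{i\neq j}w_{ij}\|1_{Z_{ij}}(1-P_{ij})F\|^2 .$$
Apply Lemma \ref{mst} to $[n]$, with the lengths given by the squared norms in the last sum, both orientations added. Then apply Lemma \ref{hardy} to the resulting tree, with a root in $K$. This shows that the sum is at least $\lambda/840$. $\Box$

\begin{theorem}\label{main}
For every $\varepsilon>0$ and $0<\beta\leq1$ there is $n_0$ such that the following holds for $n\geq n_0$, all $q$ and all weights. Every irreducible representation $\pi$ of $SL(n,q)$ of level at least $2$ satisfies
$$\gamma(\pi)\geq(1+\sigma-\varepsilon)\,\gamma_1,\qquad\sigma=\min\{1/q,\ \beta/4000\}.$$
\end{theorem}
{\it Proof.} By Theorem \ref{cut} we may assume $\gamma(\pi)\leq4\lambda$. Fix $r\geq4$ and $0<\varepsilon'<1$. Take the vector given by Proposition \ref{inv} for $r$ and $\varepsilon'$, and let $F$ be its amplitude. By Proposition \ref{dom},
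\begin{equation}\label{reduce}
\gamma(\pi)+\varepsilon'\lambda\geq\E(F).
\end{equation}
The energy of $F$ is the sum of the energies of its restrictions to fixed dimensions $(a,b)$. For $a+b\geq2$ the ratio of energy to squared norm is at least $(1-q^{-2r})(1+\sigma)\gamma_1$. This follows from Lemma \ref{sector}, (\ref{star}) and $\lambda\geq\gamma_1/2$. Proposition \ref{unc} with $d=1$ now gives
$$\E(F)\geq(1-3600\,q^{2-r})(1-q^{-2r})(1+\sigma)\gamma_1 .$$
By Theorem \ref{cut} again, $\lambda\leq2c_1\gamma_1/\beta$. It remains to take $r$ large and $\varepsilon'$ small, depending only on $\varepsilon$ and $\beta$. $\Box$

\begin{corollary}\label{ald}
Fix $\beta$.
\begin{itemize}
\item[{\rm(i)}] For $n$ large in terms of $q$ and $\beta$, the identity $\gamma=\gamma_1$ holds for all weights. Every eigenfunction on $G$ for the eigenvalue $\gamma$ then has the form $g\mapsto\sum_{v\in V}h_v(gv)$.
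\item[{\rm(ii)}] For uniform multiples it suffices that $n\geq\exp(Cq^4\log q)$, with $C$ absolute.
\item[{\rm(iii)}] As $n\to\infty$, we have $\gamma/\gamma_1\to1$ uniformly in $q$ and in the weights.
\end{itemize}
\end{corollary}
{\it Proof.} Part (iii) is immediate. For (i) take $\varepsilon=\sigma/2$. Then only representations of level one attain $\gamma$, and their matrix coefficients have the stated form. For (ii) we have $\beta=1$, and $\sigma$ is of order $1/q$. In the preceding proof one can take $r=40$ and $\varepsilon'$ of order $1/q$. In Lemma \ref{quiet} this makes $\delta$ of order $q^{-2}$, so that $M=O(q^2)$ and $L=O(q^4)$. $\Box$

\vspace{0.3cm}
{\large Remark.} The size of $n$ is used only to find the set $K$ and to leave room outside it. We expect (\ref{aldous}) to hold for uniform multiples without any restriction on $n$, but our argument does not give this.

\sect{8 The complete graph.}
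Let $w_{ij}=1$ and $\mu_{ij}=\mu$ for all $i\neq j$, so that $\lambda=n-1$. Put $\theta=1-\mu(0)$ and note that $\theta\geq\beta/2$.

\begin{theorem}\label{complete}
For fixed $\beta$ we have $\gamma=(\theta+o(1))\,n$ as $n\to\infty$, uniformly in $q$ and $\mu$.
\end{theorem}
{\it Proof.} The indicator of a coordinate vector has energy $\theta(n-1)$, which gives the upper bound.

For the lower bound fix a large $r\geq5/\beta$ and let $\pi$ attain $\gamma$. From (\ref{reduce}), Lemma \ref{sector}(i) and Proposition \ref{unc} with $d=0$ we get, for large $n$,
$$\gamma+\varepsilon'n\geq(1-3600\,q^{2-r})\gamma_* .$$
So it is enough to show that $\gamma_*\geq\theta n-O(\sqrt n)$. We treat vectors; covectors are treated in the same way.

Let $c(x,y)$ be the symmetric jump rates of the column chain. Let $h$ be positive on $V_J\setminus\{0\}$ and zero elsewhere. If $\phi$ is supported on this set, the inequality of arithmetic and geometric means gives
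$$\E(\phi)\geq\sum_x|\phi(x)|^2\Phi(x),\qquad\Phi(x)=\sum_yc(x,y)\Bigl(1-\frac{h(y)}{h(x)}\Bigr).$$
Suppose that $x\in V_J$ has $m$ nonzero coordinates. The chain leaves $V_J$ at rate $2r\theta m$. Within $V_J$, the number $m$ goes up by one at rate $\theta m(n-2r-m)$ and down by one at rate at most $m(m-1)$.

Take $h=\sqrt n$ for $m=1$ and $h=1/(m-1)$ for $m\geq2$. For $m=1,2$ we find $\Phi\geq\theta(n-2)-2\sqrt n$. For $m\geq3$, using $2r\theta\geq5$, we find
$$\Phi\geq2r\theta m+\theta(n-2r-m)-\frac{m(m-1)}{m-2}\geq\theta n+5(m-1)-3m\geq\theta n.\qquad\Box$$

For a prime $p$ let $\kappa(n,p)$ be the Kazhdan constant of $SL(n,p)$ with respect to the matrices $e_{ij}(1)$. This is the infimum of $\max_{i\neq j}\|e_{ij}(1)f-f\|$ over unit vectors in representations without nonzero fixed vectors.

\begin{corollary}
For every fixed prime $p$ we have $\kappa(n,p)=(1+o(1))\sqrt{2/n}$.
\end{corollary}
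{\it Proof.} Take $\mu$ uniform on $\{1,-1\}$, so that $\theta=1$ and $\beta$ depends only on $p$. The mean of $\|e_{ij}(1)f-f\|^2$ over $i\neq j$ is $2\E(f)/(n(n-1))$. Theorem \ref{complete} gives the lower bound.

The upper bound is \.Zuk's (see \cite{Sha,Kas}). On $V\setminus\{0\}$ take the indicator of the $n$ coordinate vectors minus its mean. This function has squared norm $n-o(1)$, and each $e_{ij}(1)$ moves it by $\sqrt2$. $\Box$

\end{document}
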